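\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Db}{\mathbb D}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Ec}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\mathrm{Re}\,}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\ip}{\langle}{\rangle}
\theoremstyle{definition}
\newtheorem{deff}{Definition}[section]
\newtheorem{nott}[deff]{Notation}
\newtheorem{ex}[deff]{Example}
\theoremstyle{plain}
\newtheorem{teo}[deff]{Theorem}
\newtheorem{lem}[deff]{Lemma}
\newtheorem{prop}[deff]{Proposition}
\newtheorem{cor}[deff]{Corollary}

\title[Unitary Dilations of Three Commuting Matrices]{Undecidability of the Unitary Dilation Problem for Three Commuting Matrices}
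\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given three commuting contractive matrices, we consider the problem of determining whether they dilate to three commuting unitary operators. We show that no algorithm solves this problem, even for nilpotent matrices of a fixed size with rational entries. By And\^o's theorem, the number three cannot be lowered. We also show that the triples of this size which have a unitary dilation do not form a semi-algebraic set. The proof rests on the structure of the measures which annihilate the polynomials on a bundle of tori.
\end{abstract}
\maketitle

\section{Introduction}

Let $T=(T_1,\dots,T_d)$ be commuting contractions on a Hilbert space $H$. A unitary dilation of $T$ is a tuple $U$ of commuting unitary operators on a Hilbert space containing $H$ such that
\begin{equation}\label{eq:dil}
\ip{U^kh,h'}=\ip{T^kh,h'}
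\end{equation}
for every $h,h'\in H$ and every $k\in\N^d$. B.\ Sz.-Nagy~\cite{SzNagy} proved that such a dilation always exists when $d=1$, and T.\ And\^o~\cite{Ando} proved the same for $d=2$. For $d=3$, S.\ Parrott~\cite{Parrott} found nilpotent matrices with no unitary dilation; even von Neumann's inequality may fail (cf.~\cite{Varopoulos,CrabbDavie}).

These examples left open the problem of recognizing which tuples do have a unitary dilation (cf.~\cite{LevyShalit,Shalit} for surveys). W.\ Arveson~\cite{Arveson} showed that this happens precisely when von Neumann's inequality holds for all matrix-valued polynomials. This is an infinite family of conditions, even when $H$ is finite-dimensional. Several sufficient conditions are known which consist of finitely many operator inequalities (cf.~\cite{Brehmer,GKVW,BDHS}), and those of S.\ Brehmer characterize the existence of a \emph{regular} dilation. Concerning small matrices, commuting $2\times2$ contractions always have a unitary dilation (cf.~\cite{Drury,Holbrook}), while four commuting $3\times 3$ contractions need not have one (cf.~\cite{ChoiDavidson}). Finally, if~\eqref{eq:dil} is only required for finitely many $k$, then the problem for matrices becomes finite-dimensional (cf.~\cite{McCarthyShalit}).

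In this paper we show that no finite criterion exists for three or more matrices. In Theorem~\ref{teo:main} we construct a curve of commuting triples of fixed size along which the existence of a unitary dilation encodes an arbitrary recursively enumerable set. It follows that the problem is undecidable, and that it cannot be expressed by finitely many polynomial inequalities, even with auxiliary variables (cf.~Corollary~\ref{cor:main}). As far as we know, neither statement has appeared for any $d$. Our results concern dilations, hence the matrix-valued von Neumann inequality; we make no claim about the scalar inequality.

The main idea is related to the work of M.\ Calzi~\cite{Calzi} on Clark measures of rational inner functions, which extends results of~\cite{BCS,ABBCS} on the bidisc. He shows that the polynomials are not dense in $L^2$ of such a measure when the corresponding level set contains a `bundle of tori', because limits of polynomials stay holomorphic along almost every torus of the bundle. We use a similar mechanism for the spectral measures of a dilation. We force some of these measures to live on $I\times\T$, where $I$ is an arc. Orthogonality to the polynomials then becomes a condition on each torus separately. It makes the moments vanish on one edge of the quadrant $\N^2$, while sums of such measures can have arbitrary summable moments off that edge. Thus, finitely many matrix entries can impose a \emph{boundary condition} on an infinite array of moments. Linear recurrences with boundary conditions suffice to simulate a computation.

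Two further ingredients are classical. The use of isometric steps to carry relations from a tuple to its dilations goes back to~\cite{Parrott}. The coding of computations by multiplications and divisibility tests is due to M.\ Minsky~\cite{Minsky} (cf.\ also~\cite{Conway}). We also mention that the boundary of an orthant is used to simulate zero tests in~\cite{Gamarnik}, and that an undecidability theorem in fixed size is known for quantum correlations (cf.~\cite{FMS}).

The paper is organized as follows. In Section~\ref{sec:2} we state the main theorem and derive its consequences. In Section~\ref{sec:3} we discuss bundles of tori and an extremal problem which produces them. In Section~\ref{sec:4} we translate linear systems on $\N^2$ into dilation problems. In Section~\ref{sec:5} we encode counter machines and conclude the proof.

\section{Unitary Dilations of Commuting Triples}\label{sec:2}

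\begin{nott}
We write $\Db$ for the unit disc, $\T$ for the unit circle, $\N=\{0,1,\dots\}$ and $\N^*=\N\setminus\{0\}$. Tori carry their normalized Haar measures, and $\Z^2$ is ordered componentwise. Scalar products are linear in the first argument.

The coordinates of $\T^3$ are $x,y,z$, and $w^k\coloneqq x^{k_1}y^{k_2}z^{k_3}$ for $k\in\Z^3$. If $\eta$ is a measure or an integrable function on $\T^2$, we set $\widehat\eta(a,b)\coloneqq\int x^{-a}y^{-b}\,d\eta$. A function on $\T$ has \emph{negative frequencies} if its Fourier coefficients vanish on $\N$.

For $D\in\N$, a \emph{$D$-dilation} of $T$ is a tuple of commuting unitary operators satisfying~\eqref{eq:dil} for $\abs k\le D$.
\end{nott}

\begin{teo}\label{teo:main}
Let $R$ be a recursively enumerable subset of $\N$. Then there are $N\in\N^*$ and a semi-algebraic mapping $t\mapsto T(t)$, from $(0,1]$ into the triples of commuting nilpotent contractive real $N\times N$ matrices, such that the following hold:
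\begin{enumerate}
\item[\textnormal{(1)}] if $t$ is rational, then $T(t)$ has rational entries, which can be computed from $t$;
\item[\textnormal{(2)}] if $T(t)$ has a unitary dilation, then $t=4^{-m}$ for some $m\in\N^*$;
\item[\textnormal{(3)}] for $k\in\N$, the triple $T(4^{-2^k})$ has a unitary dilation if and only if $k\notin R$.
\end{enumerate}
\end{teo}

The proof is completed in Section~\ref{sec:5}. We first record its consequences.

\begin{cor}\label{cor:main}
There is $N_0$ such that the following hold for every $d\ge3$ and every $N\ge N_0$:
\begin{enumerate}
\item[\textnormal{(1)}] no algorithm decides whether $d$ commuting nilpotent contractive $N\times N$ matrices with rational entries have a unitary dilation;
\item[\textnormal{(2)}] the set of $d$-tuples of commuting $N\times N$ contractions which have a unitary dilation is not semi-algebraic;
\item[\textnormal{(3)}] for every $D\in\N$, some $d$-tuple of commuting $N\times N$ contractions has a $D$-dilation but no unitary dilation.
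\end{enumerate}
\end{cor}

\begin{proof}
Adding a zero direct summand, or appending zero matrices to a tuple, does not affect the existence of a unitary dilation. We may therefore use the curve of Theorem~\ref{teo:main}, with $R$ not recursive, for every $d\ge 3$ and every large $N$. This gives (1). Since $\N\setminus R$ is infinite, the set of $t$ for which $T(t)$ has a unitary dilation is countably infinite, hence not semi-algebraic. This gives (2).

By Naimark's theorem, $T$ has a $D$-dilation if and only if $(T^k)_{\abs k\le D}$ is the list of moments of a positive matrix-valued measure on $\T^d$. This means that $N^{-1}(T^k)_{\abs k\le D}$ lies in the convex hull of the compact semi-algebraic set
\[
\{(\zeta^kvv^*)_{\abs k\le D}\colon \zeta\in\T^d,\ v\in\C^N,\ \abs v=1\}.
\]
This convex hull is semi-algebraic by the theorems of Carath\'eodory and Tarski--Seidenberg. Hence, (3) follows from (2).
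\end{proof}

\section{Bundles of Tori}\label{sec:3}

The following elementary lemma is related to the obstruction of~\cite{Calzi}.

\begin{lem}\label{lem:tori}
Let $I\ne\T$ be a closed arc, and let $\eta$ be a complex measure on $\T^2$ concentrated on $I\times\T$. If $\widehat\eta$ vanishes on $\N^2$, then it vanishes on $\Z\times\N$.
\end{lem}

\begin{proof}
Take $b\in\N$. The image of $y^{-b}\eta$ under the first projection is concentrated on $I$ and annihilates the polynomials in $\overline x$. These are dense in $C(I)$ by the theorems of Runge and Stone--Weierstrass, so that this image is $0$.
\end{proof}

In order to produce such bundles, we need a finite set of conditions which forces a function to be unimodular on an arc, but not on the whole circle. We use the conformal mapping of $\Db$ onto a lens.

\begin{deff}\label{def:block}
Set $\vartheta(\xi)\coloneqq\xi/(1+\sqrt{1+\xi^2})$ for $\abs\xi\le1$, with the principal square root. For $\omega\in\{1,i\}$ and $x\in\T$, define
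\[
\psi_1\coloneqq\overline x\,\frac{\vartheta(\omega\overline x)+1}{1+i},\quad
\psi_2\coloneqq\overline x\,\frac{\vartheta(\omega\overline x)-1}{1+i},\quad
\psi_3\coloneqq\overline x^2,\quad
\psi_4\coloneqq\frac{\overline x}2\Big(\vartheta(\omega\overline x)-\frac{\omega\overline x}2\Big),
\]
and set $(d_1,d_2,d_3,d_4)\coloneqq(0,0,1,2)$. We add a superscript $\omega$ when needed.

Let $(p_s)$ and $(p'_s)$, $s=1,\dots,4$, be orthonormal bases of two copies of $\C^4$. We define fifteen triples $(u_j,u'_j,c_j)$. The first twelve are the $(p_s,p'_{s'},0)$ with $s\ne s'$, in any order, and
\begin{align*}
(u_{13},u'_{13},c_{13})&\coloneqq(p_1-p_2,\ p'_1+p'_2,\ 1-i),\\
(u_{14},u'_{14},c_{14})&\coloneqq\big((1+i)p_1-\tfrac\omega2p_3-2p_4,\ p'_1+p'_3+p'_4,\ 1\big),\\
(u_{15},u'_{15},c_{15})&\coloneqq(xp_3,\ p'_3,\ 1).
\end{align*}
\end{deff}

\begin{lem}\label{lem:lens}
Take $\omega\in\{1,i\}$. Consider the matrix functions $\Phi$ on $\T$ whose entries $\ip{\Phi p_s,p'_{s'}}$ lie in the closed unit ball of $L^\infty(\T)$, such that each $x^{d_s}\Phi p_s$ has negative frequencies, and such that
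\begin{equation}\label{eq:probes}
\int_\T x^n\ip{\Phi u_j,u'_j}=c_j\delta_{n,1}\qquad(n\in\N,\ j=1,\dots,15).
\end{equation}
Then the following hold:
\begin{enumerate}
\item[\textnormal{(1)}] there is exactly one such $\Phi$, and it is given by $\Phi p_s=\psi_sp'_s$;
\item[\textnormal{(2)}] $\abs{\psi_1}=1>\abs{\psi_2}$ where $\Re(\omega\overline x)>0$, and $\abs{\psi_2}=1>\abs{\psi_1}$ where $\Re(\omega\overline x)<0$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\lambda\in\C$,
\begin{equation}\label{eq:lens}
\abs{1-\lambda^2}^2-4\abs\lambda^2=(2-\abs{\lambda+1}^2)(2-\abs{\lambda-1}^2),
\end{equation}
and the two factors on the right have sum $2(1-\abs\lambda^2)$. Hence, the lens $L$ defined by the two inequalities $\abs{\lambda\pm1}\le\sqrt2$ is also defined by $\abs\lambda\le1$ and $2\abs\lambda\le\abs{1-\lambda^2}$. The function $\vartheta$ belongs to the disc algebra and satisfies $\abs\vartheta\le1$, $2\vartheta=\xi(1-\vartheta^2)$ and $\vartheta(\xi)=\xi/2+O(\xi^3)$. In particular, it takes values in $L$. It follows that $\abs{\psi_s}\le1$ and that $x^{d_s}\psi_s$ has negative frequencies. For $\Phi p_s=\psi_sp'_s$, substitution gives $\ip{\Phi u_j,u'_j}=c_j\overline x$ for every $j$, whence~\eqref{eq:probes}.

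Conversely, let $\Phi$ be as in the statement. Since $\ip{\Phi u_j,u'_j}$ has negative frequencies, it equals $c_j\overline x$. The first twelve conditions then show that $\Phi p_s=\overline x\,\varphi_s(\overline x)p'_s$, where the $\varphi_s$ are holomorphic on $\Db$, $\abs{\varphi_s}\le1$, and $\varphi_4(\xi)=O(\xi^2)$. Set $\varphi\coloneqq(1+i)\varphi_1-1$. The last three conditions read
\[
(1+i)\varphi_2=\varphi-1,\qquad\varphi=\tfrac\omega2\varphi_3+2\varphi_4,\qquad\varphi_3(\xi)=\xi.
\]
Thus, $\varphi$ takes values in $L$ and $\varphi(\xi)=\omega\xi/2+O(\xi^2)$. By the Schwarz lemma, $2\varphi/(1-\varphi^2)=\omega\xi$, so that $\varphi(\xi)=\vartheta(\omega\xi)$. This proves (1).

If $\abs\xi=1$, then~\eqref{eq:lens} vanishes at $\lambda=\vartheta(\xi)$, so that the larger of the numbers $\abs{\lambda\pm1}$ equals $\sqrt2$. Taking real parts in $1/\lambda-\lambda=2\overline\xi$, we see that $\Re\lambda$ has the sign of $\Re\xi$ whenever $\Re\xi\ne0$. This proves (2).
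\end{proof}

By (2) and compactness, we may fix $\delta\in(0,1]$ and a partition of $\T$ into four Borel sets, with characteristic functions $\chi_s^\omega$ ($s=1,2$, $\omega=1,i$), such that
\begin{equation}\label{eq:slack}
1-\abs{\psi_s^\omega}^2\ge\delta\chi_s^\omega .
\end{equation}

\section{Linear Systems on the Quadrant}\label{sec:4}

\begin{deff}\label{def:system}
A \emph{quadrant system} has finitely many unknowns $\Lambda_0,\Lambda_1,\ldots\colon\N^2\to\C$, which are required to vanish at $(0,0)$. It consists of the condition
\begin{enumerate}
\item[(S)] $\Lambda_0(a,b+1)=\gamma\,\delta_{a,0}\delta_{b,0}$ for every $a,b\in\N$,
\end{enumerate}
where $\abs\gamma\le1$, and of finitely many conditions of the following types:
\begin{enumerate}
\item[(L)] $\sum_\alpha \ell_\alpha\Lambda_\alpha=0$, where $\ell_\alpha\in\C$;
\item[(T)] $\Lambda_\alpha(a+1,b)=\Lambda_\beta(a,b+q)$ for every $a,b\in\N$, where $q\in\N^*$;
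\item[(B$_1$)] $\Lambda_\alpha(a,0)=0$ for every $a\in\N$;
\item[(B$_2$)] $\Lambda_\alpha(0,b)=0$ for every $b\in\N$.
\end{enumerate}
\end{deff}

\begin{teo}\label{teo:real}
To every quadrant system one may associate a triple $T$ of commuting nilpotent contractions on a finite-dimensional Hilbert space, so that the following hold:
\begin{enumerate}
\item[\textnormal{(1)}] if the system has a solution with $\max_\alpha\norm{\Lambda_\alpha}_{\ell^1}\le\eps_0$, then $T$ has a unitary dilation;
\item[\textnormal{(2)}] if $T$ has a unitary dilation, then the system has a bounded solution.
\end{enumerate}
Here, $\eps_0>0$ depends only on the number of unknowns and of conditions.
\end{teo}

The triple will consist of two compressed shifts, coupled at finitely many vectors. The powers of $z$ serve to keep the different couplings from interfering.

\begin{proof}
\textsc{Step I.} We first introduce two finite-dimensional Hilbert spaces $E,F$ by listing their orthonormal bases. To each basis vector $e$ we attach a finite set $\Delta_e\subseteq\Z^2$. We also list some $E$-valued polynomials in $x,y$, which we call \emph{relations}.
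\begin{itemize}
\item The space $F$ has a basis vector $f$, with $\Delta_f=\{(0,0)\}$.
\item Each unknown $\Lambda_\alpha$ gives $e_\alpha\in E$, with $\Delta_{e_\alpha}=\{(0,0)\}$. Each condition (L) gives the relation $\sum_\alpha \ell_\alpha e_\alpha$.
\item Condition (S) gives $e_*\in E$, with $\Delta_{e_*}=\{(1,0),(0,0),(0,1)\}$, and the relations $xe_*-e_0$ and $ye_*$.
\item Each condition (T) gives a new $e\in E$, with $\Delta_e=\{(1,0)\}\cup\{(0,b)\colon0\le b\le q\}$, and the relations $y^qe-e_\alpha$ and $xe-e_\beta$.
\item Each condition (B$_1$) gives two \emph{blocks of direction $1$}, one for each $\omega\in\{1,i\}$. A block consists of new vectors $p_s=p^\omega_s\in E$ and $p'_s\in F$, $s=1,\dots,4$, with
\[
\Delta_{p'_s}=\{(0,b)\colon-15\le b\le0\},\qquad\Delta_{p_s}=\Delta_{p'_s}\cup\{(a,-15)\colon0\le a\le d_s\},
\]
and carries the data of Definition~\ref{def:block}. The condition also gives the relation $e_\alpha-\sum_\omega(p_1^\omega+p_2^\omega)$.
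\item Each condition (B$_2$) gives two \emph{blocks of direction $2$} and a relation in the same way, with the roles of $x$ and $y$ exchanged.
\end{itemize}
From now on, formulae are written for blocks of direction $1$; for the other blocks, exchange $x$ and $y$. Observe that each $\Delta_e$ has a least element and contains every point lying between two of its points. In addition, every monomial $x^ay^be$ which occurs in a relation has $(a,b)$ maximal in $\Delta_e$.

Let $G\subseteq L^2(\T^3;E)$ be spanned by the monomials $x^ay^bz^le$ with $(a,b)\in\Delta_e$ and $0\le l\le16$. Define $G'\subseteq L^2(\T^3;F)$ likewise, with $-1\le l\le15$. We call $l$ the \emph{level}. Let $S$ and $S'$ be the compressions of the multiplications by $x,y,z$ to $G$ and $G'$. By the above property of the $\Delta_e$, these are commuting nilpotent triples, and $S^k$, $S'^k$ are the compressions of the multiplication by $w^k$, for $k\in\N^3$.

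Let $H\subseteq G$ be spanned by the following \emph{generators}:
\begin{enumerate}
\item[(a)] the monomials of $G$ of level $16$;
\item[(b)] $z^lv$, where $v$ is a relation and $0\le l\le15$;
\item[(c)] in each block, $y^{-r}z^lu_j$, where either $1\le j\le14$ and $0\le r\le j\le l\le15$, or $r=j=l=15$.
\end{enumerate}
Let $H'\subseteq G'$ be spanned by the following generators:
\begin{enumerate}
\item[(a$'$)] the monomials of $G'$ of level $-1$;
\item[(b$'$)] $f$;
\item[(c$'$)] in each block, $y^{-r}z^lu'_j$, where $1\le j\le15$ and $0\le l\le j\le r\le15$.
\end{enumerate}
We call \emph{couplings} the following triples $(A,B,c)$: the triple $(ye_*,f,\gamma)$, to which we give direction $1$, and, in each block, the triples
\[
(y^{-j}z^ju_j,\ y^{-j}z^ju'_j,\ c_j)\qquad(j=1,\dots,15),
\]
to which we give the direction of the block. In every coupling, $A$ is a generator of $H$ orthogonal to all the other generators of $H$, the same holds for $B$ in $H'$, and $\abs c\le\norm A\norm B$.

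The span of the generators (a) is invariant under $S$. The generators (b), and those of type (c) with $j=15$, are killed by $S_1$ and $S_2$. The other generators (c) are killed by $S_1$, while $S_2$ lowers $r$, or kills them if $r=0$. Finally, $S_3$ raises the level of the generators (b) and (c). Hence, $S_\nu H$ is contained in $H$ and is orthogonal to every $A$, for $\nu=1,2,3$. Similarly, $S_1'^*$ kills the generators (c$'$), $S_2'^*$ raises $r$ or kills them, and $S_3'^*$ lowers the level. Hence, $S_\nu'^*H'$ is contained in $H'$ and is orthogonal to every $B$.

From now on, $S$ and $S'$ denote the compressions of these triples to $H$ and $H'$. Define
\[
C_\nu h\coloneqq\sum c\,\frac{\ip{h,A}}{\norm A^2\norm B^2}\,B,\qquad
T_\nu\coloneqq\begin{pmatrix}S_\nu&0\\C_\nu&S'_\nu\end{pmatrix}\quad\text{on }H\oplus H',
\]
where the sum runs over the couplings of direction $\nu$, so that $C_3=0$. We have just seen that $C_\mu S_\nu=0$ and $S'_\nu C_\mu=0$ for all $\mu,\nu$. Therefore, the $T_\nu$ commute and are nilpotent. They are contractions: indeed, $\norm{C_\nu}\le1$, the ranges of $C_\nu$ and $S'_\nu$ are orthogonal, and $S_\nu A=0$ for every coupling of direction $\nu$.

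For $k\in\N^3$ we have
\begin{align}
\ip{T^kh_1,h_2}&=\ip{w^kh_1,h_2}&&\text{if $h_1,h_2\in H$ or $h_1,h_2\in H'$},\label{eq:T1}\\
\ip{T^kh',h}&=0&&\text{if $h\in H$ and $h'\in H'$}.\label{eq:T2}
\end{align}
In addition, if $h$ and $h'$ are generators of $H$ and $H'$, then
\begin{equation}\label{eq:T3}
\ip{T^kh,h'}=\begin{cases}c&\text{if $(h,h',c)$ is a coupling of direction $\nu$ and $\abs k=k_\nu=1$},\\0&\text{otherwise}.\end{cases}
\end{equation}

\textsc{Step II.} Let us prove (1). Take a solution with $\max_\alpha\norm{\Lambda_\alpha}_{\ell^1}\le\eps_0\coloneqq\frac12\sqrt{\delta/\dim E}$. To each basis vector $e$ of $E$ outside the blocks we attach an array $\Theta_e$ on $\N^2$. Set $\Theta_{e_\alpha}\coloneqq\Lambda_\alpha$ and $\Theta_{e_*}(a+1,b)\coloneqq\Lambda_0(a,b)$. If $e$ comes from a condition (T), set
\[
\Theta_e(a,b+q)\coloneqq\Lambda_\alpha(a,b),\qquad\Theta_e(a+1,b)\coloneqq\Lambda_\beta(a,b);
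\]
these prescriptions are compatible by (T). All the remaining entries are set equal to $0$. In each case, $\Theta_e$ vanishes on $\Delta_e$. Define
\[
\eta_e\coloneqq\sum_{a,b\in\N}\Theta_e(a,b)x^{-a}y^{-b}.
\]
In a block coming from the condition (B$_1$) for $\Lambda_\alpha$, set $\eta_{p_s^\omega}\coloneqq\chi_s^\omega(x)\eta_{e_\alpha}$ for $s=1,2$, and $\eta_{p_s^\omega}\coloneqq0$ for $s=3,4$. Because of (B$_1$), the function $\eta_{e_\alpha}$ has negative frequencies on each torus $\{x\}\times\T$. The same then holds for the $\eta_{p_s^\omega}$.

Define $\Psi(x,y)\colon E\to F$ by $\Psi p_s\coloneqq\psi_sp'_s+\eta_{p_s}f$ in each block, and by $\Psi e\coloneqq\eta_ef$ outside the blocks. Write $\psi_e\coloneqq\psi_s$ if $e=p_s$, and $\psi_e\coloneqq0$ outside the blocks. By~\eqref{eq:slack},
\[
\abs{\eta_e}^2\le\frac{4\eps_0^2}\delta(1-\abs{\psi_e}^2)=\frac{1-\abs{\psi_e}^2}{\dim E}
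\]
for every $e$. The Cauchy--Schwarz inequality then gives $\norm{\Psi(x,y)}\le1$. Let $U$ be the triple of multiplications by $x,y,z$ on $L^2(\T^3;F\oplus E)$, and define
\[
V(h\oplus h')\coloneqq(\Psi h+h')\oplus(I-\Psi^*\Psi)^{1/2}h .
\]
We shall show that $V^*U^kV=T^k$ for every $k\in\N^3$; the case $k=0$ shows that $V$ is an isometry. The diagonal parts agree by~\eqref{eq:T1}.

To recover~\eqref{eq:T2}, we check that $\ip{w^kh',\Psi h}=0$ for all monomials $h=x^ay^bz^le$ of $G$ and $h'$ of $G'$. The $p'_s$-component of $\Psi h$ contains only negative powers of $x$, since $a\le d_s$ if $e=p_s$, while that of $w^kh'$ contains none. For the $f$-component, we need the Fourier coefficients of $x^ay^b\eta_e$ to vanish on $\N^2$. Outside the blocks, this holds because $\Theta_e$ vanishes on $\Delta_e$. For $e=p_1,p_2$, it holds because $b\le0$ and $\eta_e$ contains only negative powers of $y$. For $e=p_3,p_4$ it is trivial.

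It remains to check that $\ip{w^k\Psi h,h'}$ is given by~\eqref{eq:T3} for all generators $h,h'$. Since $\Psi$ does not depend on $z$, this number vanishes when the level of $h$ exceeds that of $h'$. This leaves three cases.

If $h$ has type (b) and $h'$ has type (c$'$), then $h'$ contains a negative power of $y$, while the corresponding components of $w^k\Psi h$ contain none. So we get $0$.

If $h=z^lv$ has type (b) and $h'=f$, then we may assume that $l=k_3=0$. Since $\int x^ay^b\eta_e=\Theta_e(a,b)$ outside the blocks, and since the $\chi_s^\omega$ have sum $1$, the conditions (L) and the definition of the $\Theta_e$ give $0$ for every relation $v\ne ye_*$. For $v=ye_*$ we get $\Theta_{e_*}(k_1,k_2+1)$, which equals $\gamma\delta_{k_1,1}\delta_{k_2,0}$ by (S).

If $h=y^{-r}z^lu_j$ and $h'=y^{-r'}z^{l'}u'_{j'}$, then we get $0$ unless they lie in the same block, $l'=l+k_3$, and $r=r'+k_2$. In that case
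\[
j\le l\le l'\le j'\le r'\le r\le j,
\]
so that $(h,h',c_j)$ is a coupling and $k_2=k_3=0$. We then get $c_j\delta_{k_1,1}$ by Lemma~\ref{lem:lens}. This proves (1).

\textsc{Step III.} We now turn to (2). Let $U$ be a unitary dilation of $T$ on a space $\Kc$. If the projection of $U^kh$ onto a subspace has norm $\norm h$, then it equals $U^kh$. Consequently, for $k\in\N^3$,
\[
U^kh=w^kh\quad\text{if }h,\,w^kh\in H,\qquad\qquad U^{-k}h'=w^{-k}h'\quad\text{if }h',\,w^{-k}h'\in H'.
\]
For a basis vector $e$ of $E$, every generator (a) involving $e$ is obtained in this way from the one at the least element of $\Delta_e$. For a basis vector of $F$, the same holds for the generators (a$'$), starting from the point $(0,0)$. Every other generator is carried into the span of the generators (a), or (a$'$), by a power of $z$. Hence, there are unit vectors $g_e\in\Kc$ such that the linear mapping $J\colon w^ke\mapsto U^kg_e$, defined on all $(E\oplus F)$-valued Laurent polynomials, is the identity on $H\oplus H'$. In particular,
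\begin{equation}\label{eq:J}
\ip{U^kJh_1,Jh_2}=\ip{T^kh_1,h_2}\qquad(h_1,h_2\in H\oplus H',\ k\in\N^3).
\end{equation}

For each basis vector $e$ of $E$, define
\[
\Theta_e(a,b)\coloneqq\ip{U_1^aU_2^bg_e,g_f}\qquad(a,b\in\N),
\]
and set $\Lambda_\alpha\coloneqq\Theta_{e_\alpha}$. These arrays are bounded by $1$. Applying~\eqref{eq:J} and~\eqref{eq:T2} to $z^{-1}f$ and $z^{16}e$, with $k=(a,b,17)$, we get
\begin{equation}\label{eq:rev}
\ip{U_1^aU_2^bg_f,g_e}=0\qquad(a,b\in\N).
\end{equation}
In particular, $\Lambda_\alpha(0,0)=0$. By~\eqref{eq:J} and~\eqref{eq:T3}, for every relation $v$ the number $\ip{U_1^aU_2^bJv,g_f}$ equals $\gamma\delta_{a,1}\delta_{b,0}$ if $v=ye_*$, and $0$ otherwise. This gives (L). It gives (T), since both sides of (T) equal $\Theta_e(a+1,b+q)$. It also gives (S), since $\Lambda_0(a,b+1)=\Theta_{e_*}(a+1,b+1)$.

\textsc{Step IV.} It remains to prove (B$_1$), as (B$_2$) is symmetric. In view of the corresponding relation, it suffices to show that $\Theta_{p_s}(a,0)=0$ for $s=1,2$ in each block of direction $1$. Fix such a block, and write $g_s\coloneqq g_{p_s}$ and $g'_s\coloneqq g_{p'_s}$. Let $\Ec_1$ and $\Ec$ be the spectral measures of $U_1$ and $(U_1,U_2)$.

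Applying~\eqref{eq:J} and~\eqref{eq:T1} to the vectors $z^{16}p_s$, $z^{-1}p'_s$ and $z^{-1}f$, we get, for $a,b\in\N$,
\begin{gather}
\ip{U_1^ag_s,g_s}=\ip{U_1^ag'_s,g'_s}=\delta_{a,0},\label{eq:haar}\\
\ip{U_1^aU_2^bg_f,g'_s}=\ip{U_1^aU_2^bg'_s,g_f}=0.\label{eq:orth}
\end{gather}
By~\eqref{eq:haar}, the measures $\norm{\Ec_1(\,\cdot\,)g_s}^2$ and $\norm{\Ec_1(\,\cdot\,)g'_s}^2$ equal the Haar measure. Hence, $\ip{\Ec_1(\,\cdot\,)g_s,g'_{s'}}$ has a density bounded by $1$, which we take as the entry $\ip{\Phi p_s,p'_{s'}}$ of a matrix function $\Phi$. Applying~\eqref{eq:J} and~\eqref{eq:T2} to $y^{-15}z^{-1}p'_{s'}$ and $x^{d_s}y^{-15}z^{16}p_s$, with $k=(a,0,17)$, we see that $x^{d_s}\Phi p_s$ has negative frequencies. Applying~\eqref{eq:J} and~\eqref{eq:T3} to the couplings of the block, with $k=(n,0,0)$, we get~\eqref{eq:probes}. Therefore, $\Phi p_s=\psi_sp'_s$ by Lemma~\ref{lem:lens}.

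Take $s\in\{1,2\}$ and set $g\coloneqq g_s-\psi_s(U_1)g'_s$. Then $\norm{\Ec_1(\,\cdot\,)g}^2$ has density $1-\abs{\psi_s}^2$, which vanishes on a half-circle. Thus, the measure $\eta\coloneqq\ip{\Ec(\,\cdot\,)g,g_f}$ is concentrated on a bundle of tori $I\times\T$, with $I$ a closed half-circle. Since $\psi_s$ is a uniform limit of polynomials in $\overline x$, formulae~\eqref{eq:rev} and~\eqref{eq:orth} show that
\[
\widehat\eta(a,b)=\ip{g,U_1^aU_2^bg_f}=0\qquad(a,b\in\N).
\]
By Lemma~\ref{lem:tori}, $\ip{U_1^ag,g_f}=0$ for every $a\in\Z$. On the other hand, \eqref{eq:orth} gives $\ip{U_1^ag'_s,g_f}=0$ for every $a\in\Z$. Consequently, $\ip{U_1^ag_s,g_f}=0$ for every $a$, as required.
\end{proof}

\section{Counter Machines}\label{sec:5}

Before proving Theorem~\ref{teo:main}, we pass from arrays to sequences. For $\lambda\colon\N^*\to\C$, set $\norm\lambda_*\coloneqq\sum_nn\abs{\lambda(n)}$. We write $\delta_m$ for the characteristic function of $\{m\}$.

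\begin{deff}
A \emph{sequence system} has finitely many unknowns $\lambda_0,\lambda_1,\ldots\colon\N^*\to\C$. It consists of the condition $\lambda_0=\gamma\delta_1$, where $\abs\gamma\le1$, and of finitely many equations
\begin{equation}\label{eq:seq}
\sum_s\ell_s\kappa_s^n\lambda_{\alpha_s}(q_sn+r_s)=0\qquad(n\in\N),
\end{equation}
where the sum is finite, $\abs{\ell_s},\abs{\kappa_s}\le1$, $q_s,r_s\in\N^*$, and $0^0=1$.
\end{deff}

\begin{lem}\label{lem:seq}
To every sequence system one may associate a quadrant system with the same $\gamma$, so that the following hold:
\begin{enumerate}
\item[\textnormal{(1)}] a bounded solution of the quadrant system gives a bounded solution of the sequence system;
\item[\textnormal{(2)}] a solution of the sequence system gives a solution of the quadrant system whose arrays have $\ell^1$ norm at most $K\max_\alpha\norm{\lambda_\alpha}_*$, where $K$ depends only on the number of terms.
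\end{enumerate}
The numbers $\ell_s,\kappa_s$ enter the quadrant system only as coefficients of conditions \textnormal{(L)}.
\end{lem}

\begin{proof}
Take an unknown $\Lambda_\alpha$ for each $\lambda_\alpha$, and two unknowns $X_s,Y_s$ for each term of each equation~\eqref{eq:seq}. Besides (S), impose
\begin{align*}
X_s(a+1,b)&=\kappa_sX_s(a,b+q_s),&(X_s-\Lambda_{\alpha_s})(0,b)&=0,\\
Y_s(a+1,b)&=X_s(a,b+r_s),&\textstyle\big(\sum_s\ell_sY_s\big)(a,0)&=0.
\end{align*}
This is a quadrant system once $\kappa_sX_s$, $X_s-\Lambda_{\alpha_s}$ and $\sum_s\ell_sY_s$ are introduced as further unknowns by conditions (L).

Given a solution, set $\lambda_\alpha\coloneqq\Lambda_\alpha(0,\,\cdot\,)$, so that $\lambda_\alpha(0)=0$ and $\lambda_0=\gamma\delta_1$. Then
\[
X_s(a,b)=\kappa_s^a\lambda_{\alpha_s}(q_sa+b),\qquad Y_s(n+1,0)=\kappa_s^n\lambda_{\alpha_s}(q_sn+r_s),
\]
so that~\eqref{eq:seq} holds. Conversely, given the $\lambda_\alpha$, define $\Lambda_\alpha(0,\,\cdot\,)$, $X_s$ and $Y_s(a+1,b)$ by the above formulae, and set the remaining entries equal to $0$. This is a solution, and $\norm{Y_s}_{\ell^1}\le\norm{X_s}_{\ell^1}\le2\norm{\lambda_{\alpha_s}}_*$.
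\end{proof}

A \emph{machine} has a finite set $Q$ of states, including an initial state $\sigma_0$ and a halting state $\sigma_h$, and one register containing some $n\in\N^*$. Each state other than $\sigma_h$ carries one instruction of one of two forms, where $q$ is a prime:
\begin{itemize}
\item replace $n$ with $qn$ and go to $\sigma'$;
\item if $q\mid n$, replace $n$ with $n/q$ and go to $\sigma'$; otherwise, keep $n$ and go to $\sigma''$.
\end{itemize}
These are counter machines whose counters are stored as exponents of distinct primes. We shall use the following classical result (cf.~\cite[Chapters 11 and 14]{Minsky}).

\begin{prop}\label{prop:minsky}
For every recursively enumerable $R\subseteq\N$ there is a machine which, started at $(\sigma_0,2^k)$, reaches $\sigma_h$ if and only if $k\in R$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{teo:main}]
\textsc{Step I.} Take a machine as in Proposition~\ref{prop:minsky}. For a function $\lambda=(\lambda_\sigma)_{\sigma\in Q}$ on $Q\times\N^*$, let $(P\lambda)(\sigma',n')$ be the sum of the values of $\lambda$ on the configurations whose successor is $(\sigma',n')$. Let $M$ be an integer larger than $2\operatorname{Card}Q$ and than all the primes which occur. Each branch of an instruction is injective and multiplies $n$ by at most $M$. Hence, $P$ has norm at most $M$ for the supremum norm, and also for the norm $\sum_\sigma\norm{\lambda_\sigma}_*$.

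Fix a rational $\theta\in(0,1]$, to be chosen later. For $t\in(0,1]$, consider the unknowns $\lambda_0,\nu,\rho,\lambda$ and the conditions
\begin{gather}
\lambda_0=\theta t\,\delta_1,\qquad\rho(1)=\lambda_0(1),\label{eq:M1}\\
\rho(n)-\tfrac12\rho(n+1)=\nu(n),\qquad(4^{-n}-t)\nu(n)=0\qquad(n\in\N^*),\label{eq:M2}\\
\lambda=\tfrac1{2M}P\lambda+\delta_{\sigma_0}\otimes\nu,\qquad\lambda_{\sigma_h}=0.\label{eq:M3}
\end{gather}
Let us write them as a sequence system. The second condition in~\eqref{eq:M1} and those in~\eqref{eq:M2} have the form~\eqref{eq:seq}, with $\kappa_s\in\{0,1,1/4\}$. For~\eqref{eq:M3}, introduce one more unknown $\mu$ for each branch of the instruction of each state $\sigma$. For $n\in\N^*$ and $q\nmid n'$, impose
\begin{align*}
\mu(qn)&=\lambda_\sigma(n),\quad\mu(n')=0&&\text{for a multiplication},\\
\mu(n)&=\lambda_\sigma(qn)&&\text{for a division},\\
\mu(qn)&=0,\quad\mu(n')=\lambda_\sigma(n')&&\text{for a failed test}.
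\end{align*}
Splitting $n'$ into residue classes modulo $q$, we obtain equations of the form~\eqref{eq:seq}. Moreover, $(P\lambda)(\sigma',\,\cdot\,)$ is the sum of the $\mu$ over the branches which lead to $\sigma'$, so that~\eqref{eq:M3} takes this form as well.

Let $T(t)$ be the triple associated with this system by Lemma~\ref{lem:seq} and Theorem~\ref{teo:real}. The constants $K$ and $\eps_0$ do not depend on $t$ or $\theta$. We choose $\theta$ so that $KM\theta\le\eps_0$.

\textsc{Step II.} We claim that $T(t)$ has a unitary dilation if and only if $t=4^{-m}$ for some $m\in\N^*$ such that the machine, started at $(\sigma_0,m)$, never halts.

Observe first that, if $\nu=c\delta_m$, then the first equation in~\eqref{eq:M3} has a unique bounded solution, namely
\begin{equation}\label{eq:run}
\lambda=c\sum_{j}(2M)^{-j}\delta_{\pi_j},
\end{equation}
where $\pi_0,\pi_1,\dots$ is the finite or infinite run starting at $(\sigma_0,m)$. If $c\ne0$, then $\lambda_{\sigma_h}=0$ precisely when this run never halts.

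Assume that $T(t)$ has a unitary dilation, so that the system has a bounded solution. If $\nu=0$, then $\rho(n)=2^{n-1}\theta t$, which is unbounded. Hence, $\nu\ne0$, and~\eqref{eq:M2} forces $t=4^{-m}$ and $\nu=c\delta_m$ for some $m\in\N^*$ and $c\ne0$. The run then never halts.

Conversely, assume that $t=4^{-m}$ and that the run never halts. Set $c\coloneqq2^{-m-1}\theta$ and $\nu\coloneqq c\delta_m$. Set $\rho(n)\coloneqq2^{n-m}c$ for $n\le m$ and $\rho(n)\coloneqq0$ for $n>m$. Define $\lambda$ by~\eqref{eq:run}, and $\lambda_0$ and the $\mu$ by their equations. This is a solution, since $\rho(1)=4^{-m}\theta$. Each of its sequences has norm $\norm{\,\cdot\,}_*$ at most $2Mmc\le M\theta$. By Lemma~\ref{lem:seq} and Theorem~\ref{teo:real}, $T(t)$ has a unitary dilation. This proves the claim, hence (2) and (3).

\textsc{Step III.} It remains to represent $T(t)$ by matrices. In the proof of Theorem~\ref{teo:real}, the space $G\oplus G'$ and its orthonormal basis of monomials do not depend on $t$. The generators and the couplings have coordinates in $\Q(i)[t]$. The orthogonal projectors onto $H$ and $H'$ are therefore semi-algebraic functions of $t$; for rational $t$, they have entries in $\Q(i)$ and can be computed by linear algebra. The same then holds for $T(t)$, extended by $0$ to $G\oplus G'$.

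Finally, replace each matrix $X+iY$, with $X,Y$ real, by $\left(\begin{smallmatrix}X&-Y\\Y&X\end{smallmatrix}\right)$. The resulting triple is unitarily equivalent to $T(t)\oplus\overline{T(t)}$, which has a unitary dilation if and only if $T(t)$ does. This gives (1).
\end{proof}

We conclude with the simplest instance of the construction.

\begin{ex}
Consider the machine whose only instruction doubles the register and returns to $\sigma_0$. It never halts. By \textsc{Step II} above, the corresponding triple $T(t)$, $t\in(0,1]$, has a unitary dilation exactly when $t\in\{4^{-m}\colon m\in\N^*\}$. On the other hand, for each $D\in\N$ the set of $t$ for which $T(t)$ has a $D$-dilation is semi-algebraic and contains this sequence, so that it contains an interval $(0,t_D)$. Thus, every truncated problem is solvable for all sufficiently small $t$, while the full problem is solvable only along a geometric progression.
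\end{ex}

\end{document}
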